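\documentclass[10pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}

\newcommand{\Dn}{\Delta_{\mathrm{nor}}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dec}{dec}
\DeclareMathOperator{\sh}{sh}

\title{A Layered-Code Barrier to Refining the Kalai--Kleitman Diameter Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Kalai--Kleitman argument bounds the diameter of a polyhedron using only the fact that its dual simplicial complex is normal. Write $\Dn(d,n)$ for the largest diameter of a normal complex with at most $n$ vertices and facets of size $d$. By a construction from coding theory, we prove that
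\[
    \Dn(d,n)\geq n^{\left(\frac12-o(1)\right)\log_2\log_2 d}
\]
for $2d\leq n\leq d^{O(1)}$, and that an exponent of the same order persists for much larger $n$. We then allow a step to exchange up to $k$ vertices, and obtain matching upper and lower bounds: the largest diameter of a normal complex with $n/k\leq\rho$ is
\[
    \rho^{\Theta(\log\rho)}.
\]
The upper bound is a dimension-free Kalai--Kleitman theorem and applies to simple polyhedra. The lower bound shows that quasi-polynomial growth is the true answer in this setting. The complexes that we construct are not claimed to be polytopal.
\end{abstract}

\section{Introduction}\label{sec:intro}

No pivot rule for the simplex method can reach an optimal vertex in fewer steps than the distance to it in the graph of the feasible region. This is the main reason to study $\Delta_u(d,n)$, the largest graph diameter among pointed $d$-dimensional polyhedra with $n$ facets. Hirsch's proposed bound $n-d$ was refuted by Klee and Walkup~\cite{KW} for unbounded polyhedra and by Santos~\cite{San12} for polytopes. In the other direction, Kalai and Kleitman~\cite{KK} proved that
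\begin{equation}\label{eq:KK}
    \Delta_u(d,n)\leq n^{O(\log d)}.
\end{equation}

Their proof needs very little geometry. Consider a simplicial complex whose facets all have $d$ vertices. In its \emph{dual graph}, two facets are adjacent when they share $d-1$ vertices. The complex is \emph{normal} if, for every face, including the empty one, the facets containing that face induce a connected subgraph. The dual complex of a simple pointed polyhedron is normal, and its dual graph is the graph of the polyhedron. The bound \eqref{eq:KK} holds for all normal complexes~\cite{EHRR,San13}.

This raises the question of how much of \eqref{eq:KK} is real. How fast must the exponent grow, and does the $\log^2$ behavior produced by repeated halving ever occur? We give an explicit lower bound for the exponent. We also show that the $\log^2$ behavior is exactly right for the scale-free form of the problem.

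\paragraph{Notation.} Logarithms are to base $2$, and $[m]=\{1,\ldots,m\}$. The \emph{rank} of a complex is the common size of its facets. For an integer $k\geq1$, two facets $F,F'$ are \emph{$k$-adjacent} if $|F\setminus F'|\leq k$, and $\diam_k$ is the diameter of the resulting graph. Let $\Dn(d,n)$ be the maximum of $\diam_1$ over normal complexes of rank $d$ with at most $n$ vertices. Let $\Phi(\rho)$ be the supremum of $\diam_k$ over all $k\geq1$ and all normal complexes, of any rank, with at most $\rho k$ vertices.

\subsection{Main Results}\label{sec:main}

Our first result, proved in Section~\ref{sec:lower}, concerns the ordinary diameter.

\begin{theorem}\label{thm:pivot}
Fix $0<\beta<1/2$. As $d\to\infty$, uniformly over all $n\geq2d$ with $\log\log n\leq(\log d)^\beta$,
\begin{equation}\label{eq:pivot}
    \Dn(d,n)\geq n^{\left(\frac12-\beta-o(1)\right)\log\log d}.
\end{equation}
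In particular, $\Dn(d,n)\geq n^{(1/2-o(1))\log\log d}$ whenever $2d\leq n\leq d^{O(1)}$.
\end{theorem}

Thus a bound of the form $(n-d)^{\log G_d}$ can hold for normal complexes only if $G_d\geq(\log d)^{1/2-o(1)}$.

Our second result, proved in Section~\ref{sec:sharp}, measures the size of a complex in units of the step length.

\begin{theorem}\label{thm:long}
There are absolute constants $c,C>0$ such that, for all sufficiently large $\rho$,
\begin{equation}\label{eq:long}
    \rho^{\,c\log\rho}\leq\Phi(\rho)\leq\rho^{\,C\log\rho}.
\end{equation}
The lower bound is attained by complexes whose rank $d$ satisfies $0.99d\leq k<d$.
\end{theorem}

For $k=1$, the upper bound is the Kalai--Kleitman bound $n^{O(\log n)}$. For general $k\leq d$, it says that any two vertices of a simple pointed $d$-polyhedron with $n$ facets are joined by a chain of at most $(2n/k)^{O(\log(2n/k))}$ faces of dimension at most $k$. The lower bound shows that only the constant in this exponent can be improved by an argument that uses normality alone. Table~\ref{tab:bounds} collects the results.

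\begin{table}[!ht]
\centering
\begin{tabular}{l|l|l}
\toprule
Regime & Lower bound & Behavior of the exponent\\
\midrule
$k=1$, $2d\leq n\leq d^{O(1)}$ & $n^{(1/2-o(1))\log\log d}$ & at least of order $\log\log d$\\
$k=1$, $n\geq 2d$, $\log\log n\leq(\log d)^\beta$ & $n^{(1/2-\beta-o(1))\log\log d}$ & at least of order $\log\log d$\\
$n/k\leq\rho$, worst case over $k$ & $\rho^{\,c\log\rho}$ & optimal up to a constant factor\\
\bottomrule
\end{tabular}
\caption{Lower bounds for the diameters of normal complexes.}
\label{tab:bounds}
\end{table}

Both lower bounds come from \emph{layered codes}, defined in Section~\ref{sec:codes}, and from two operations on them. The first multiplies the number of layers by a large factor $K$, while the alphabet grows by a factor of only about $4$. Iterating it gives the lower bound in Theorem~\ref{thm:long}, but it makes the words very long. The second operation squares the number of layers and roughly squares the alphabet, while lengthening the words only slightly. Repeating it makes the word length negligible, which gives Theorem~\ref{thm:pivot}.

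\subsection{Related Work}\label{sec:related}

For polyhedra, Todd~\cite{Todd} brought \eqref{eq:KK} to the form $(n-d)^{\log G_d}$ with $G_d=d$. Sukegawa~\cite{Suk} obtained $G_d=O(d/\log d)$, and Liu, Ge and Ye~\cite{LGY} obtained $G_d=O(d/(\log d)^2)$. The last paper also proves that its estimate is optimal as a count of the leaves of the recurrence, and notes that this implies no lower bound on any diameter. That remark is our starting point. Versions of the Kalai--Kleitman bound and of Larman's bound~\cite{Lar} for normal complexes are given by Santos~\cite{San13} and by Benedetti and Menara~\cite{BM}.

Eisenbrand, H\"ahnle, Razborov and Rothvo\ss~\cite{EHRR} studied the limits of these arguments through connected layer families, and constructed families of length $\Omega(n^2/\log n)$. Whether such families have polynomial length was the subject of the Polymath~3 project; see~\cite{San13}. The distance layers of a normal complex form a connected layer family, so Theorem~\ref{thm:pivot} applies to that model too.

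OpenAI has recently reported polytopes whose diameter exceeds every fixed power of the number of facets. We know this work only through the account of Chen and Wiebe~\cite{CW}, which states no rate, and we cannot compare \eqref{eq:pivot} with a rate that its proof may yield. The reported result already implies that $\Dn$ is not polynomially bounded, and we do not claim this qualitative fact as new. Our contributions are the explicit rate in Theorem~\ref{thm:pivot} and the matching bounds in Theorem~\ref{thm:long}. Neither follows from superpolynomial growth alone, and our proofs do not use the reported result.

Several ingredients are borrowed. The use of two budgets, one rising and one falling along the layers, comes from~\cite{EHRR} and from H\"ahnle's examples described in~\cite{San13}. Hiding a symbol in a coefficient of a polynomial is Shamir's secret sharing~\cite{Sha}, and its version on algebraic curves is due to Chen and Cramer~\cite{CC}. Our substitution step is modeled on concatenation of codes~\cite{For}. The upper bound in Theorem~\ref{thm:long} adapts the halving argument of~\cite{KK}.

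\section{Preliminaries}\label{sec:pre}

Apart from the Riemann--Roch theorem and the prime number theorem, we use one external result.

\begin{theorem}[Ogg~\cite{Ogg}, Ihara~\cite{Iha}, Tsfasman--Vl\u{a}du\c{t}--Zink~\cite{TVZ}]\label{thm:curves}
Let $p$ be an odd prime and let $g\geq1$ be a power of two. There is a smooth, projective, geometrically irreducible curve over $\FF_{p^2}$ with genus at most $g$ and at least $(p-1)g$ rational points.
\end{theorem}

The curve is the modular curve $X_0(8g)$, which has index $12g$, and the points counted are its supersingular points. The following consequence is standard; compare~\cite{CC}.

\begin{lemma}\label{lem:sharing}
Let $p\geq5$ be prime, and let $N\geq p$ and $0\leq r\leq N$ be integers. There is a vector space $\cC$ over $\FF_{p^2}$, of dimension at most $r+8N/p+1$, with linear functionals $f\mapsto f(0),f(1),\ldots,f(N)$ such that
\begin{enumerate}
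\item[(i)] the values of any $r+1$ of these functionals can be prescribed arbitrarily;
\item[(ii)] at most $r+8N/p$ of them vanish at any given $f\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g$ be the least power of two with $(p-1)g\geq N+2$. Then $g<2(N+2)/(p-1)\leq4N/p$. Choose distinct rational points $O,O_0,\ldots,O_N$ on the curve of Theorem~\ref{thm:curves}. Let $\cC$ be the Riemann--Roch space of the divisor $(r+2g)O$, and let $f(i)$ be the value of $f$ at $O_i$. The dimension is at most $r+2g+1$, and a nonzero $f$ has at most $r+2g$ zeros. Subtracting up to $r+1$ of the points $O_i$ leaves a divisor of degree at least $2g-1$. By Riemann--Roch, each of these points therefore lowers the dimension by exactly one, which gives (i).
\end{proof}

\section{A Layered-Code Lower Bound on the Diameter}\label{sec:lower}

We first show that a long layered code gives a normal complex of large diameter. We then develop the two operations and combine them.

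\subsection{Layered Codes and Normal Complexes}\label{sec:codes}

Let $X$ be a finite set of \emph{positions} and $\Sigma$ a finite \emph{alphabet}. A \emph{word} is a partial function from $X$ to $\Sigma$. We identify it with its graph in $X\times\Sigma$ and call the elements of the graph its \emph{letters}. A family of words is \emph{hereditary} if it is nonempty and closed under taking subsets.

An \emph{$(L,P,q,\eta)$-code} is a sequence $\cD_1,\ldots,\cD_L$ of hereditary families, called \emph{layers}, with $|X|=P$ and $|\Sigma|\leq q$, such that:
\begin{enumerate}
\item[(C1)] $\cD_t\cap\cD_{t''}\subseteq\cD_{t'}$ whenever $t\leq t'\leq t''$;
\item[(C2)] a word lying in two different layers has at most $\eta P$ letters;
\item[(C3)] every word of $\cD_t$ is contained in a word of $\cD_t$ with at least $(1-\eta)P$ letters.
\end{enumerate}

\begin{example}\label{ex:trivial}
For $t\in[q]$, let $\cD_t$ consist of the words that use only the symbol $t$. This is a $(q,P,q,0)$-code. Our aim is to make $L$ far larger than $q$ while keeping $\eta$ small.
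\end{example}

\begin{lemma}[From codes to complexes]\label{lem:complex}
Suppose that an $(L,P,q,\eta)$-code exists, and let $d,k\geq1$ be integers with $d\leq(1-\eta)P$ and $d-k>2\eta P$. Then there is a normal complex of rank $d$ with at most $2qP$ vertices and $\diam_k\geq2L-2$.
\end{lemma}

\begin{proof}
Take two disjoint copies of $X\times\Sigma$, and write a subset of their union as a pair $(U,V)$. For $2\leq e\leq2L$, let
\[
    \cF_e=\left\{(U,V):\ U\in\cD_{\lceil e/2\rceil},\ V\in\cD_{\lfloor e/2\rfloor},\ |U|+|V|=d\right\}.
\]
These families are nonempty by (C3). Their members are the facets of our complex.

Suppose that a facet in $\cF_e$ and a facet in $\cF_{e'}$ are equal or $k$-adjacent. They share more than $2\eta P$ vertices, hence more than $\eta P$ in one of the two copies. By (C2), either $\lceil e/2\rceil=\lceil e'/2\rceil$ or $\lfloor e/2\rfloor=\lfloor e'/2\rfloor$, so $|e-e'|\leq1$. A path from $\cF_2$ to $\cF_{2L}$ therefore has at least $2L-2$ steps.

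To prove normality, fix a face $(A,B)$. By (C1), the set
\[
    H=\left\{e:\ A\in\cD_{\lceil e/2\rceil},\ B\in\cD_{\lfloor e/2\rfloor}\right\}
\]
is an interval. From now on, consider only facets containing $(A,B)$. Each of them lies in some $\cF_e$ with $e\in H$. Call such a facet \emph{left} if it has the form $(U,B)$, and \emph{right} if it has the form $(A,V)$. By (C3), both kinds occur in $\cF_e$ for every $e\in H$.

Given $(U,V)\in\cF_e$, extend $U$ to a word $U'\in\cD_{\lceil e/2\rceil}$ of size $d-|B|$. Exchanging the elements of $V\setminus B$ for those of $U'\setminus U$, one at a time, joins $(U,V)$ to a left facet within $\cF_e$. In the same way, any left facet $(U,B)$ of $\cF_e$ is joined to any right facet $(A,V)$ of $\cF_e$, by exchanging $U\setminus A$ for $V\setminus B$. Hence the facets under consideration in $\cF_e$ form a connected set.

Finally, let $e,e+1\in H$. If $\lceil e/2\rceil=\lceil(e+1)/2\rceil$, then $\cF_e$ and $\cF_{e+1}$ have the same left facets. Otherwise the floors agree, and they have the same right facets. Thus the facets containing $(A,B)$ induce a connected subgraph.
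\end{proof}

\subsection{Multiplying the Length by Substitution}\label{sec:subst}

The first operation replaces each position of a code by a block of positions. A block can represent a symbol in $K$ different ways, one for each of $K$ phases, and the whole code is traversed once in every phase.

Let $\Omega$ be a set of at least two \emph{values}. A \emph{switch} with $K$ phases, value set $\Omega$ and defect $\varepsilon$ consists of hereditary families $\cE_{t,\omega}$ of words on $m$ positions, for $t\in[K]$ and $\omega\in\Omega$, such that:
\begin{enumerate}
\item[(S1)] if $W\in\cE_{t,\omega}\cap\cE_{t'',\omega''}$ with $t\leq t''$ and $(t,\omega)\neq(t'',\omega'')$, then $|W|\leq\varepsilon m$, and $W\in\cE_{t',\omega'}$ for all $t\leq t'\leq t''$ and all $\omega'\in\Omega$;
\item[(S2)] every word of $\cE_{t,\omega}$ is contained in a word of $\cE_{t,\omega}$ with at least $(1-\varepsilon)m$ letters.
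\end{enumerate}

\begin{lemma}[Substitution]\label{lem:subst}
Suppose that there are an $(L,P,q,\eta)$-code and a switch as above, with $|\Omega|\geq q$ and an alphabet of size $q'$. Then there is a $(KL,Pm,q',\eta+\varepsilon)$-code.
\end{lemma}

\begin{proof}
Regard the alphabet of the code as a subset of $\Omega$. The new positions are $X\times[m]$, so a word $W$ consists of blocks $W_x$, for $x\in X$. Suppose that every block lies in $\bigcup_\omega\cE_{t,\omega}$. By (S1), a block lies in $\cE_{t,\omega}$ either for exactly one $\omega$ or for all $\omega$. Define the word $\dec_t(W)$ on $X$ by giving $x$ the value $\omega$ in the first case, and leaving $x$ empty in the second.

Let $\cD'_{t,z}$ consist of those $W$ for which $\dec_t(W)$ is defined and belongs to $\cD_z$. Order the pairs $(t,z)\in[K]\times[L]$ lexicographically. Deleting letters from $W$ can only delete letters from $\dec_t(W)$, so these families are hereditary.

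Let $W$ lie in the layers $(t,z)<(t'',z'')$. If $t<t''$, then (S1) shows that $|W|\leq\varepsilon Pm$ and that $\dec_{t'}(W)$ is the empty word for $t\leq t'\leq t''$. So $W$ lies in all intermediate layers. If $t=t''$, then $\dec_t(W)\in\cD_z\cap\cD_{z''}$, and again $W$ lies in all intermediate layers. In this case at most $\eta P$ blocks receive a value, and the others have at most $\varepsilon m$ letters each. This proves (C1) and (C2).

For (C3), extend $\dec_t(W)$ to a word $w\in\cD_z$ with at least $(1-\eta)P$ letters. For each $x$ in the domain of $w$, use (S2) to extend $W_x$ within $\cE_{t,w(x)}$. The result decodes to a subword of $w$ and has at least $(1-\eta-\varepsilon)Pm$ letters.
\end{proof}

\subsection{A Switch with Four Symbols per Value}\label{sec:switch}

Giving each phase its own symbols yields a switch with $K|\Omega|$ symbols. The heart of the paper is that $4|\Omega|$ symbols suffice, even when $|\Omega|$ is only polynomial in $K$.

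\begin{theorem}\label{thm:switch}
Let $K\geq2$ and $\ell\geq8K^2$ be integers, and let $p\geq30\ell^2$ be prime. There is a switch with $K$ phases, $\ell p^2$ values, $4\ell p^2$ symbols, $m=2\ell^{K+1}p$ positions and defect $8K^2/\ell$.
\end{theorem}

We first describe the objects used in the construction.

\paragraph{Sites and cells.}
Put $\FF=\FF_{p^2}$ and $Q=p^2$. For $1\leq i\leq K+1$, let
\[
    N_i=2\ell^{i+1}p,\qquad r_i=\frac{iN_i}{\ell^2}.
\]
A \emph{site} is a tuple $(a_1,\ldots,a_K,x)\in\ZZ_\ell^K\times[N_1]$. An \emph{$i$-cell} is the set of all sites with prescribed $a_i,\ldots,a_K$; it has $N_i$ elements. The only $(K+1)$-cell is the set of all sites. For $i\leq K$, the \emph{class} of an $i$-cell is its value of $a_i$. Each $(i+1)$-cell is the union of $\ell$ different $i$-cells, one of each class.

\paragraph{Sheets.}
For $i\in[K]$, let $\cC_i$ be given by Lemma~\ref{lem:sharing} with $N=N_i$ and $r=r_i$. Since $8/p\leq1/(2\ell^2)$ and $N_i\geq2\ell^2$,
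\begin{equation}\label{eq:Ci}
    \dim\cC_i\leq\frac{(K+1)N_i}{\ell^2},
    \qquad\text{and a nonzero $f\in\cC_i$ has at most }\frac{(i+\frac12)N_i}{\ell^2}\text{ zeros}.
\end{equation}
Identify each $i$-cell with $[N_i]$. Let $\xi_1,\ldots,\xi_K$ be functions from the sites to $\FF$, to be chosen in Lemma~\ref{lem:generic}. An \emph{$i$-sheet} over an $i$-cell is the graph of $\xi_i+f$ on that cell, where $f\in\cC_i$. Its \emph{secret} is $f(0)$.

Let $i<j\leq K$, and let $\Gamma$ be a $j$-sheet over a $j$-cell. An $i$-cell inside that $j$-cell is \emph{bad for $\Gamma$} if some $i$-sheet over it shares more than $N_i/(2\ell)$ points with $\Gamma$.

\begin{lemma}\label{lem:generic}
The functions $\xi_i$ can be chosen so that the following holds. For all $i<j\leq K$ and every $j$-sheet $\Gamma$, at most a fraction $\alpha=4(K+3)/\ell$ of the $i$-cells under $\Gamma$ are bad for $\Gamma$.
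\end{lemma}

\begin{proof}
Choose all values of all $\xi_i$ independently and uniformly. Fix $i<j$, a $j$-cell and $f\in\cC_j$, and condition on $\xi_j$. This fixes $\Gamma$. Put $h=N_i/(2\ell)$. By \eqref{eq:Ci}, a given $i$-cell is bad with probability at most
\[
    Q^{(K+1)N_i/\ell^2}\binom{N_i}{h}Q^{-h}
    \leq Q^{h/4}(2e\ell)^hQ^{-h}\leq Q^{-h/2}.
\]
Here we used $\ell\geq8(K+1)$ and $Q^{1/4}=\sqrt p\geq2e\ell$. These events are independent for the $M=N_j/N_i$ different $i$-cells. Hence more than $\alpha M$ of them occur with probability at most
\[
    2^MQ^{-\alpha Mh/2}=2^MQ^{-(K+3)N_j/\ell^2}.
\]
We have $2^M\leq Q^{N_j/\ell^2}$, and there are at most $Q^{(K+1)N_j/\ell^2}$ choices of $f$. So the probability of failure, for the given $i$, $j$ and $j$-cell, is at most $Q^{-N_j/\ell^2}\leq Q^{-2p}$. The number of such triples is at most $K^2\ell^K<Q^{2p}$.
\end{proof}

Fix such a choice. Let $Z$ be a partial function from the sites to $\FF$, and let $i\in[K]$. We say that $Z$ is \emph{free on} an $i$-cell if, for every $v\in\FF$, its restriction to that cell is contained in an $i$-sheet with secret $v$. We call $Z$
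\begin{itemize}
\item \emph{$i$-free} if it is free on every $i$-cell;
\item \emph{$i$-active for $(u,v)\in\ZZ_\ell\times\FF$} if its restriction to each $i$-cell of class $u$ is contained in an $i$-sheet with secret $v$, and it is free on all other $i$-cells;
\item \emph{$i$-transverse} if it shares at most $N_i/(2\ell)$ points with every $i$-sheet.
\end{itemize}
We also call $Z$ \emph{$(K+1)$-free} if $|Z|\leq r_{K+1}$. All of these properties hold for the empty set and pass to subsets.

\begin{lemma}\label{lem:ladder}
Let $i\in[K]$.
\begin{enumerate}
\item[(a)] If $Z$ is $i$-free, then it is $i$-active for every pair $(u,v)$. If $Z$ is $i$-active for two different pairs, then it is $i$-free.
\item[(b)] If $Z$ is $i$-free, then it is $(i+1)$-free.
\item[(c)] If $Z$ is $i$-active for some pair and is $i$-transverse, then it is $(i+1)$-free.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion of (a) is immediate. For the second, let the pairs be $(u,v)$ and $(u',v')$. If $u\neq u'$, then every $i$-cell has class different from $u$ or from $u'$, so $Z$ is free on it. If $u=u'$, then on a cell of class $u$ the function $Z$ lies on two sheets with different secrets. Affine combinations of these two sheets still contain $Z$ on that cell, and they realize every secret.

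If $Z$ is free on an $i$-cell, then there it lies on two sheets with different secrets. By \eqref{eq:Ci}, it has at most $(i+\frac12)N_i/\ell^2$ points over that cell. Under the hypothesis of (b), this applies to all $i$-cells. Under that of (c), it applies to all but one of the $i$-cells in each $(i+1)$-cell, and the remaining one carries at most $N_i/(2\ell)$ points. In both cases, the number of points over an $(i+1)$-cell is at most
\[
    \ell\cdot\frac{(i+\frac12)N_i}{\ell^2}+\frac{N_i}{2\ell}
    =\frac{(i+1)N_{i+1}}{\ell^2}=r_{i+1}.
\]
For $i=K$, this is the definition of being $(K+1)$-free. For $i<K$, apply Lemma~\ref{lem:sharing}(i).
\end{proof}

The switch uses four copies of this structure, arranged in a cycle. The level $i$ rises with the phase in two of the copies and falls in the other two.

\begin{proof}[Proof of Theorem~\ref{thm:switch}]
The group $\ZZ_\ell$ acts on the sites by adding the same element to each of $a_1,\ldots,a_K$. The positions of the switch are the orbits. There are $m=N_K$ of them, and for every $i\in[K]$ and $u\in\ZZ_\ell$, each orbit contains exactly one site with $a_i=u$.

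A symbol at a position specifies a \emph{track} $\lambda\in\ZZ_4$, one of the $\ell$ sites of the orbit, and an element of $\FF$. Thus there are $4\ell p^2$ symbols, and a word $W$ splits into four partial functions $W_\lambda$ from the sites to $\FF$. The value set is $\Omega=\ZZ_\ell\times\FF$. The \emph{level} of track $\lambda$ in phase $t$ is
\[
    i_\lambda(t)=
    \begin{cases}
        t,&\lambda\text{ even},\\
        K+1-t,&\lambda\text{ odd}.
    \end{cases}
\]
In phase $t$, call track $\lambda$ \emph{free} if $W_\lambda$ is $i_\lambda(t)$-free, and \emph{almost free} if $W_\lambda$ is $(i_\lambda(t)+1)$-free. Free tracks are almost free, by Lemma~\ref{lem:ladder}(b). Let $\cE_{t,\omega}$ consist of the words $W$ such that:
\begin{enumerate}
\item[(E1)] $W_\mu$ is $i$-transverse for every track $\mu$ and every $i<i_\mu(t)$;
\item[(E2)] for some track $\lambda$, the function $W_\lambda$ is $i_\lambda(t)$-active for $\omega$, track $\lambda-1$ is almost free, and tracks $\lambda+1$ and $\lambda+2$ are free.
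\end{enumerate}
These families are hereditary.

Call $W$ \emph{neutral in phase $t$} if (E1) holds, all four tracks are almost free, and at least three are free. A neutral word lies in $\cE_{t,\omega}$ for every $\omega$: choose $\lambda$ so that all tracks other than $\lambda-1$ are free, and use Lemma~\ref{lem:ladder}(a). By Lemma~\ref{lem:ladder}(b), it has at most $4r_{K+1}=4(K+1)m/\ell\leq8K^2m/\ell$ letters. For (S1), it therefore suffices to show that $W$ is neutral in every phase $t'$ with $t\leq t'\leq t''$.

\paragraph{Condition (S1) for $t=t''$.}
Here $\omega\neq\omega''$. Let $\lambda$ and $\lambda''$ be the tracks given by (E2) for the two values.
\begin{itemize}
\item If $\lambda''=\lambda$, then track $\lambda$ is free by Lemma~\ref{lem:ladder}(a), and only $\lambda-1$ can fail to be free.
\item If $\lambda''=\lambda+1$, then tracks $\lambda+1,\lambda+2,\lambda+3$ are free, and track $\lambda=\lambda''-1$ is almost free. The case $\lambda''=\lambda-1$ is symmetric.
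\item If $\lambda''=\lambda+2$, then all four tracks are free.
\end{itemize}
In each case, $W$ is neutral.

\paragraph{Condition (S1) for $t<t''$.}
Apply (E2) in phase $t$. Exactly one of $\lambda+1,\lambda+2$ is even, so one even track is $t$-free. The other even track is $(t+1)$-free or $t$-active. It is also $t$-transverse, by (E1) in phase $t''$. By Lemma~\ref{lem:ladder}(c), it is $(t+1)$-free in either case. Hence, in phase $t$, one even track is free and the other is almost free, and in every later phase both are free.

Symmetrically, apply (E2) in phase $t''$ and (E1) in phase $t$. In phase $t''$, one odd track is free and the other is almost free, and in every earlier phase both are free.

Now let $t\leq t'\leq t''$. Since $t'>t$ or $t'<t''$, at least three tracks are free in phase $t'$, and all four are almost free. Condition (E1) in phase $t'$ follows from phase $t''$ for the even tracks, and from phase $t$ for the odd tracks. Thus $W$ is neutral in phase $t'$.

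\paragraph{Condition (S2).}
Let $W\in\cE_{t,(u,v)}$, let $\lambda$ be as in (E2), and put $j=i_\lambda(t)$. Over each $j$-cell of class $u$, choose a $j$-sheet with secret $v$ that contains the restriction of $W_\lambda$. Every position has exactly one site in these cells. Call the position \emph{good} if this site lies in no $i$-cell, $i<j$, that is bad for the chosen sheet. At every empty good position, add to track $\lambda$ the point of the chosen sheet over that site.

Condition (E2) still holds. To check (E1), consider an $i$-cell with $i<j$. If it received no new point, nothing has changed over it. Otherwise it is not bad, and the restriction of $W_\lambda$ to it is contained in the chosen $j$-sheet. This restriction then shares at most $N_i/(2\ell)$ points with each $i$-sheet, as required. By Lemma~\ref{lem:generic}, at most $(K-1)\alpha m\leq8K^2m/\ell$ positions remain empty.
\end{proof}

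\begin{corollary}\label{cor:tower}
For all integers $K\geq2$, $s\geq1$ and $\ell\geq8K^2$, there is a $(K^s,P,q,8sK^2/\ell)$-code with $P\geq\ell$ and
\begin{equation}\label{eq:tower}
    \log q\leq(2+o(1))s+O(\log\ell),\qquad
    \log P=O(sK\log\ell+s^2).
\end{equation}
The implied constants are absolute, and $o(1)$ tends to zero as $\ell\to\infty$, uniformly in $K$ and $s$.
\end{corollary}

\begin{proof}
Let $p_1$ be the least prime above $30\ell^2$, and let $p_{i+1}$ be the least prime above $2p_i$. By the prime number theorem, $p_i\leq(2+o(1))^{i-1}p_1$. Start from the $(1,1,1,0)$-code of Example~\ref{ex:trivial}, and apply Lemma~\ref{lem:subst} with the switches for $p_1,\ldots,p_s$ in turn. This is possible because $\ell p_{i+1}^2\geq4\ell p_i^2$. The final code has $q=4\ell p_s^2$ and $P=\prod_{i=1}^s2\ell^{K+1}p_i$.
\end{proof}

\subsection{Squaring the Length with Few New Positions}\label{sec:square}

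The codes of Corollary~\ref{cor:tower} have more positions than layers, so they do not yet give a large ordinary diameter. The second operation repairs this. It runs a second copy of the code inside every layer of the first. Each letter carries a tag, and the second copy reads only those letters whose tag matches the current layer of the first.

\begin{lemma}[Squaring]\label{lem:square}
Suppose that an $(L,P,q,\eta)$-code with $L\geq2$ exists. Let $B\geq1$ be an integer and put $b=3B^2\lceil\log L\rceil$. Then there is an $(L^2,\,Pb,\,4b^2q^2,\,2\eta+1/B)$-code.
\end{lemma}

\begin{proof}
Put $h=\lceil\log L\rceil$ and $r=3Bh=b/B$. Choose finite fields $T$ and $\FF$ of characteristic two with $b\leq|T|\leq2b$ and $\max\{b,q\}\leq|\FF|\leq2bq$. Regard $[b]$ as a subset of both fields, and the alphabet $\Sigma$ of the code as a subset of $\FF$. Choose distinct polynomials $\tau_1,\ldots,\tau_L$ over $T$ of degree at most $h$. Any two of them agree at no more than $h$ points.

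The new positions are $X\times[b]$, grouped into blocks $\{x\}\times[b]$. The new alphabet is $\Sigma\times T\times\FF$. A letter with symbol $(\sigma,\tau,y)$ at position $(x,j)$ is \emph{$t$-tagged} if $\tau=\tau_t(j)$. It may be tagged for several $t$. The \emph{shadow} $\sh(W)$ is the set of all pairs $(x,\sigma)$ that arise from letters of $W$. For $(t,z)\in[L]^2$, ordered lexicographically, let $\cD'_{t,z}$ consist of the words $W$ such that:
\begin{enumerate}
\item[(a)] $\sh(W)$ is a word in $\cD_t$;
\item[(b)] at most $\eta P$ blocks contain a letter that is not $t$-tagged;
\item[(c)] for every $t^*\neq t$, each block contains at most $r$ letters that are $t^*$-tagged;
\item[(d)] in each block, the points $(j,y)$ of the $t$-tagged letters lie on the graph of a polynomial over $\FF$ of degree at most $r$, and $\dec_t(W)\in\cD_z$.
\end{enumerate}
Here $\dec_t(W)$ is defined at those $x$ whose block has more than $r$ letters that are $t$-tagged. The polynomial is then unique, and the value at $x$ is its coefficient of degree $r$. These families are hereditary.

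Let $W$ lie in the layers $(t,z)<(t'',z'')$. Suppose first that $t<t''$. Then $\sh(W)\in\cD_{t'}$ for all $t\leq t'\leq t''$, and $W$ meets at most $\eta P$ blocks. This gives (a) and (b) for $t'$, and $|W|\leq\eta Pb$. Condition (c) for $t$ and for $t''$ shows that, for every $t^*\in[L]$, each block has at most $r$ letters that are $t^*$-tagged. So (c) and (d) hold for $t'$, with $\dec_{t'}(W)$ empty. Hence $W$ lies in all intermediate layers.

Suppose next that $t=t''$. Then $\dec_t(W)\in\cD_z\cap\cD_{z''}$, so again $W$ lies in all intermediate layers. Apart from the at most $\eta P$ blocks in (b) and the at most $\eta P$ blocks where $\dec_t(W)$ is defined, each block has at most $r$ letters. Thus $|W|\leq(2\eta+1/B)Pb$. This proves (C1) and (C2).

For (C3), let $W\in\cD'_{t,z}$. Extend $\sh(W)$ to $w_1\in\cD_t$ and $\dec_t(W)$ to $w_2\in\cD_z$, each with at least $(1-\eta)P$ letters. Consider any of the at least $(1-2\eta)P$ elements $x$ in both domains. There is a polynomial $f$ of degree at most $r$ that passes through the $t$-tagged letters of the block and whose coefficient of degree $r$ is $w_2(x)$. Fill empty positions $(x,j)$ with the symbols $(w_1(x),\tau_t(j),f(j))$, one at a time, for as long as this can be done without violating (c). Conditions (a), (b) and (d) are preserved.

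When this process stops, call $t^*\neq t$ \emph{saturated} if the block has exactly $r$ letters that are $t^*$-tagged. The sets of such letters for two different saturated indices share at most $h$ elements. If there were $2B$ saturated indices, the block would have at least
\[
    2Br-\binom{2B}{2}h>4B^2h>b
\]
letters, which is impossible. Every position $(x,j)$ that is still empty satisfies $\tau_t(j)=\tau_{t^*}(j)$ for some saturated $t^*$. Hence at most $2Bh\leq b/B$ positions of the block are empty. The extended word therefore has at least $(1-2\eta-1/B)Pb$ letters.
\end{proof}

\subsection{An Explicit Superpolynomial Bound}\label{sec:pivot}

It remains to choose the parameters.

\begin{proof}[Proof of Theorem~\ref{thm:pivot}]
Write $D=\log d$, and fix $\delta>0$ with $2\beta+3\delta<1$. Let $j$ be the largest integer with $(1-\delta)2^{-j-1}\log n\geq D^{\beta+\delta}$. For large $d$, we have $0\leq j\leq\log\log n\leq D^\beta$. Set
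\[
    K=\left\lfloor D^{1-2\beta-3\delta}\right\rfloor,\qquad
    s=\left\lfloor\frac{(1-\delta)\log n}{2^{j+1}}\right\rfloor,\qquad
    B=2^{j+4},\qquad
    \ell=8sK^2B.
\]
Then $s=\Theta(D^{\beta+\delta})$ and $\log\ell=O(D^\beta)=o(s)$.

Corollary~\ref{cor:tower} gives a $(K^s,P_0,q_0,1/B)$-code with
\[
    \log q_0\leq(2+o(1))s,\qquad
    \log P_0=O\left(D^{1-2\delta}+D^{2\beta+2\delta}\right)=o(D).
\]
Apply Lemma~\ref{lem:square} $j$ times, always with the same $B$. In every application, $b\leq b_*:=3B^2\lceil2^js\log K\rceil$, and $\log b_*=O(D^\beta)=o(s)$. We obtain an $(L,P,q,\eta)$-code with
\[
\begin{aligned}
    \eta&\leq2^{j+1}/B=1/8,\\
    \log P&\leq\log P_0+j\log b_*=o(D),\\
    \log q&\leq2^j\left(\log q_0+\log(4b_*^2)\right)\leq(1-\delta+o(1))\log n,\\
    \log L&=2^js\log K=\left(\frac{(1-\delta)(1-2\beta-3\delta)}{2}-o(1)\right)\log n\,\log D.
\end{aligned}
\]

Since $P\to\infty$, Lemma~\ref{lem:complex} applies with $k=1$ and rank $d_0=\lfloor7P/8\rfloor$. For large $d$, it gives a normal complex of rank $d_0\leq d$ with at most $2qP\leq n/2$ vertices and diameter at least $2L-2\geq L$. Add the same $d-d_0$ new vertices to every facet. This preserves normality and the dual graph. The new complex has rank $d$ and at most $n/2+d\leq n$ vertices, so $\Dn(d,n)\geq L$.

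All estimates are uniform in $n$ over the stated range, and $\delta$ can be taken arbitrarily small. This proves \eqref{eq:pivot}. If $n\leq d^{O(1)}$, then $\beta$ can be taken arbitrarily small as well.
\end{proof}

\section{Sharpness of the Quasi-Polynomial Bound for Long Steps}\label{sec:sharp}

We now turn to Theorem~\ref{thm:long}. The Kalai--Kleitman argument fixes one common vertex of the two ends of a range of layers at a time. To remove the dependence on the rank, we fix many common vertices at once, and tolerate a few exceptional vertices in each facet.

\begin{theorem}\label{thm:upper}
Let $\rho\geq2$ and $R=\lceil\log_{3/2}(2\rho)\rceil$. Every normal complex with at most $\rho k$ vertices satisfies
\[
    \diam_k\leq3(5\rho R)^{2R}.
\]
\end{theorem}

\begin{proof}
Fix a facet, and group all facets into layers according to their distance from it under $k$-adjacency. Say that a face \emph{occurs} in a layer if some facet of that layer contains it. By normality, the layers in which a given face occurs form an interval.

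Put $\gamma=k/(2R)$ and $w_j=(2/3)^j\rho k$. For $0\leq j\leq R$, a \emph{$j$-state} consists of a face $S$, an interval $J$ of layers and a set $U$ of vertices such that:
\begin{itemize}
\item $S$ occurs in every layer of $J$;
\item $|U|\leq w_j$;
\item every facet $F\supseteq S$ in a layer of $J$ satisfies $|F\setminus(S\cup U)|\leq j\gamma$.
\end{itemize}
Let $f_j$ be the largest value of $|J|$ in a $j$-state. Taking $S$ empty and $U$ the whole vertex set shows that $f_0$ is the total number of layers. In an $R$-state, every facet $F$ as above has $|F\setminus S|\leq w_R+R\gamma\leq k$. Any two such facets are $k$-adjacent, so $f_R\leq2$.

Let $j<R$ and $h=f_{j+1}+1$. Suppose that $(S,J,U)$ is a $j$-state with $|J|>2h$. We may assume that $U\cap S=\emptyset$. Let $J'$ consist of the first $h$ layers of $J$. Select facets containing $S$ from $J'$, one at a time, for as long as some such facet covers more than $\gamma$ vertices of $U$ that are not yet covered. At most $w_j/\gamma$ facets are selected. Let $U'\subseteq U$ be the set that they cover.

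The triple $(S,J',U')$ satisfies the first and third conditions for a $(j+1)$-state. Since $|J'|>f_{j+1}$, it violates the second, so $|U'|>2w_j/3$. In the same way, at most $w_j/\gamma$ facets containing $S$ in the last $h$ layers of $J$ cover a set $U''\subseteq U$ with $|U''|>2w_j/3$. Thus $|U'\cap U''|>w_j/3$. Some selected facets $F'$ and $F''$, one from each end, therefore satisfy
\[
    |F'\cap F''\cap U|\geq\frac{w_j/3}{(w_j/\gamma)^2}\geq\frac{k}{12\rho R^2}.
\]
The face $F'\cap F''$ occurs in every layer between those of $F'$ and $F''$. Replacing $S$ by this face, and deleting the first $h$ and the last $h$ layers from $J$, gives another $j$-state.

Each such step enlarges $S$ by at least $k/(12\rho R^2)$ vertices, so at most $12\rho^2R^2$ steps can be made in succession. Hence $f_j\leq2h(12\rho^2R^2+1)$, which gives
\[
    f_j+1\leq(5\rho R)^2(f_{j+1}+1).
\]
Applying this for $j=0,\ldots,R-1$ proves the theorem.
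\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:long}]
The upper bound follows from Theorem~\ref{thm:upper}, since $R=O(\log\rho)$.

For the lower bound, let $K$ be large, and apply Corollary~\ref{cor:tower} with $s=\lceil\log K\rceil$ and $\ell=K^3$. This gives an $(L,P,q,\eta)$-code with
\[
    L\geq K^{\log K},\qquad P\geq K^3,\qquad q\leq K^A,\qquad\eta=8s/K=o(1),
\]
where $A$ is an absolute constant. Put $d=\lfloor(1-\eta)P\rfloor$ and $k=\lceil0.99d\rceil$. For large $K$, we have $d-k>2\eta P$ and $2qP\leq3K^Ak$. Lemma~\ref{lem:complex} then shows that
\[
    \Phi(3K^A)\geq2L-2\geq K^{\log K}.
\]
Given a large $\rho$, take $K=\lfloor(\rho/3)^{1/A}\rfloor$. Since $\Phi$ is nondecreasing, \eqref{eq:long} follows.
\end{proof}

The complexes in this proof have very large rank, and $k$ is exponential in a power of $\rho$. Theorem~\ref{thm:long} therefore does not say that \eqref{eq:KK} is sharp for $k=1$.

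\section{Conclusion}\label{sec:conclusion}

We have shown that the diameter of normal complexes is at least $n^{(1/2-o(1))\log\log d}$ when $2d\leq n\leq d^{O(1)}$. When the number of vertices is measured in units of the step length, the worst-case diameter is exactly quasi-polynomial, and the Kalai--Kleitman argument is optimal up to the constant in the exponent.

Two questions are not settled here. First, our complexes are not shown to be dual to polyhedra, so the lower bounds limit every proof based on normality but do not bound $\Delta_u(d,n)$ from below. Second, we have not determined the exponent for $k=1$. The order $\log\log d$ arises because our switch needs a number of positions that is exponential in its number of phases.

\end{document}
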